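\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{exam}[theorem]{Example}
\newtheorem{defin}[theorem]{Definition}
\numberwithin{equation}{section}

\def\ko{\Bbbk}
\def\gl{\mathfrak{gl}} \def\gG{\mathfrak g} \def\gp{\mathfrak p}
\def\gX{\mathfrak X}
\def\cA{\mathcal A} \def\cD{\mathcal D} \def\cG{\mathcal G}
\def\cS{\mathcal S} \def\cV{\mathcal V} \def\cW{\mathcal W}
\def\cZ{\mathcal Z}
\def\La{\Lambda} \def\Om{\Omega}
\DeclareMathOperator{\GL}{GL} \DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom} \DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\rad}{rad} \DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\El}{El} \DeclareMathOperator{\Aut}{Aut}

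\begin{document}

\title[Matrix problems and the Gelfand--Kirillov conjecture]
{Coadjoint matrix problems \\ and the Gelfand--Kirillov conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which Lie algebras of finite dimensional associative algebras
satisfy the Gelfand--Kirillov conjecture. The answer is read off from the
matrix problem given by the coadjoint action: the conjecture holds if and
only if every indecomposable summand of a generic coadjoint element has
\emph{indivisible} vector dimension. After a finite extension of the centre
it always holds. In particular, it is true for linear groups over Dynkinian
algebras and for all parabolic subalgebras, seaweed subalgebras and
centralizers of matrices in $\gl_n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The orbit method predicts that the representations of a group in general
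position are governed by its generic coadjoint orbits. Let $\La$ be a finite
dimensional algebra over an algebraically closed field $\ko$ of
characteristic $0$, let $P$ be a finitely generated projective $\La$-module,
and let $\GL(P,\La)$ be its automorphism group, with Lie algebra
$\gl(P,\La)$. Every finite dimensional associative algebra, taken with the
commutator bracket, has this form. The coadjoint action of these groups is a
matrix problem, which was used by Drozd \cite{Dr} to study their unitary
representations. Bodnarchuk and Drozd \cite{BD} showed that this problem is
wild unless $\La$ is semisimple, while its \emph{bricks} (elements having
only scalar endomorphisms) form at most one rational family in each vector
dimension. This describes the generic orbit when a generic element is a
direct sum of bricks. For most algebras it is not.

In this paper we describe the generic orbit for \emph{all} $\La$ and $P$, and
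use the description to settle the algebraic form of the problem of general
position for these groups. Write $D(\gG)$ for the skew field of fractions of
the enveloping algebra $U(\gG)$. A \emph{Weyl field} over a field $F$ is the
skew field of fractions of a Weyl algebra $A_n(F)$, $n\ge0$.

\begin{conj}[Gelfand--Kirillov \cite{GK}]
If $\gG$ is the Lie algebra of a linear algebraic group, then $D(\gG)$ is a
Weyl field over a purely transcendental extension of $\ko$.
\end{conj}

It holds for $\gl_n$, $\mathfrak{sl}_n$ and nilpotent algebras \cite{GK}, for
solvable algebras \cite{BGR,Jo,Mc}, for certain semidirect products
\cite{Ng,Oo} and in dimension at most $8$ \cite{AOV2}. Alev, Ooms and Van den
Bergh \cite{AOV} found the first counterexamples and proposed a weak form, in
which a finite extension of the centre is allowed. Premet \cite{Pr} disproved
the conjecture for simple algebras outside the types $A$, $C$ and $G_2$; see
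also \cite{Red} for the reductive case. Thus the problem now is to decide
\emph{when} it holds.

Our main result, Theorem~\ref{main}, does this for all algebras $\gl(P,\La)$.
\emph{The conjecture holds for $\gl(P,\La)$ if and only if the vector
dimension of every indecomposable summand of a generic element of
$\gl^*(P,\La)$ is indivisible, i.e.\ the greatest common divisor of its
coordinates is $1$. The weak form always holds.} To our knowledge, the
positive part is new already for general parabolic subalgebras and
centralizers in $\gl_n$.

\begin{exam}\label{ex}
Let $m\ge1$, $0\le n\le m$ and
\[
 \gG=(\gl_m\oplus\gl_n)\ltimes(\Mat_m\oplus\Mat_m\oplus\Mat_{n\times m}),
\]
where the ideal is abelian. The coadjoint problem contains that of a pair of
matrices, so it is wild. Its generic element is indecomposable, of vector
dimension $(m,n)$. Hence $\gG$ satisfies the conjecture if and only if
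$\gcd(m,n)=1$ (Corollary~\ref{quiver}). For $n=0$ and $m\ge2$ these are, up to
central summands, counterexamples from \cite{AOV}.
\end{exam}

The proof runs two reductions side by side. The first is the reduction
algorithm for matrix problems \cite{KR,Dr}, applied to a generic element. The
usual algorithm is obstructed by loops. We continue past them by ignoring
unipotent automorphisms: then a surviving arrow between two vertices is a
full matrix, and it can be reduced \emph{before} the loops that preceded it.
The outcome is an analogue of Schofield's birational classification of quiver
moduli \cite{Sc}, in which generic summands need not be bricks. The use of
gerbes in such questions goes back to Hoffmann \cite{Ho}. The second
reduction is the little group method of Mackey and Duflo \cite{Di,Du}, carried
out over non-closed fields. It splits off Weyl algebras as long as the orbits
that occur have rational points. The idea that a missing rational point
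obstructs the conjecture comes from \cite{AOV}.

We also compute the centre of $D(\gl(P,\La))$ in terms of invariants of pairs
of matrices. When the conjecture fails, we do not decide whether the centre
is rational: this leads to the classical open problem about those invariants.
Nor do we treat Ringel's conjecture on bricks, which is stated in \cite{BD}.

Section~\ref{prel} contains notation and two lemmas on orbits.
Section~\ref{gen} describes the generic element of an arbitrary bimodule.
The main theorem is proved in Section~\ref{env} and applied in
Section~\ref{appl}.

\section{Preliminaries}\label{prel}

\subsection{Elements of bimodules}
All fields contain $\ko$, and a subscript denotes extension of scalars. Let
$E$ be a finite dimensional unital algebra over a field $F$ and $W$ be a
finite dimensional $E$-bimodule. The connected algebraic group $G=E^\times$
acts on $W$ by conjugation. The stabilizer of $w$ is the unit group of the
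algebra
\[
 \End(w)=\{a\in E\mid aw=wa\}.
\]
The category $\El(W)$ consists of the pairs $(Q,w)$, where $Q$ is a finitely
generated projective right $E$-module and $w\in\Hom_E(Q,Q\otimes_EW)$. The
isomorphism classes of objects with $Q=E$ are the conjugacy classes in $W$.
This is a Krull--Schmidt category, and its morphism spaces commute with field
extensions. Hence two objects that become isomorphic over an extension of $F$
are isomorphic over $F$. For $W=E^*$ we get the coadjoint action, and
$\End(f)=\{a\mid f([a,E])=0\}$.

Now let $F=\ko$, and let $S_1,\dots,S_q$ be the simple left $E$-modules. The
indecomposable summands of $w$ correspond to primitive idempotents
$e\in\End(w)$. The \emph{vector dimension} of such a summand is
$(\dim eS_i)_i$. If $E=\End_\La(P)$, it lists the multiplicities of the
indecomposable projectives in $eP$.

Let $\Om$ be an algebraic closure of $\ko(W)$ and $K=\ko(W)^G$. We call an
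element of $W_\Om$ \emph{generic} if it is conjugate to one whose coordinates
are algebraically independent over $\ko$. The vector dimensions of its
indecomposable summands are the same as for all elements of a dense open
subset of $W$. The orbit $O$ of the tautological element of $W_{\ko(W)}$ is
called the \emph{generic orbit}. By Rosenlicht's theorem, two generic
elements are conjugate if and only if every function from $K$ takes the same
value at both. Moreover, $O$ is defined over $K$.

\subsection{Local sections}

\begin{lemma}\label{section}
Let $E'\subseteq E$ be a unital subalgebra, $G'=E'^\times$, and let $C$ be a
vector space complement to $E'$. There is an affine open neighbourhood
$X\subseteq G$ of $1$ in the affine space $1+C$ such that the multiplication
$X\times G'\to G$ is an open immersion.
\end{lemma}

\begin{proof}
Consider the open set of $g\in G$ such that $gE'\oplus C=E$, and let $X$ be
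its intersection with $1+C$. For such $g$ there is a unique $a(g)\in E'$ with
$ga(g)\in1+C$. On the open set where $a(g)$ is invertible, the map
$g\mapsto(ga(g),a(g)^{-1})$ is inverse to the multiplication.
\end{proof}

\subsection{Descent Lemma}
Call an $F$-algebra $D$ \emph{non-splitting} if $D\otimes_F\Delta$ is a domain
for every finite dimensional division $F$-algebra $\Delta$, central or not.
This property passes to subalgebras. A Weyl field over $F$ has it, since
$A_n(F)\otimes_F\Delta$ is a domain and denominators can be cleared on either
side.

\begin{lemma}[Descent]\label{descent}
Let $Y\subseteq W$ be an $F$-subvariety that is geometrically a single
$G$-orbit. If the field $L=F(Y)$ is non-splitting, then $Y(F)\ne\emptyset$.
\end{lemma}

\begin{proof}
Let $w\in Y(L)$ be the tautological point. Take a point of $Y$ over an
extension of $F$ of finite degree $r$. Restriction of scalars turns it into an
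object $N\in\El(W)$. Geometrically $N$ is a direct sum of $r$ points of $Y$,
so $N_L\simeq w^r$. Write $N=\bigoplus N_i^{m_i}$ with pairwise
non-isomorphic indecomposables $N_i$. Then
$\End N/\rad=\prod\Mat_{m_i}(\Delta_i)$ with division algebras $\Delta_i$.
All $\Delta_i\otimes L$ are division algebras, so the objects $(N_i)_L$ remain
indecomposable and pairwise non-isomorphic. Therefore $r$ divides every $m_i$,
and $M=\bigoplus N_i^{m_i/r}$ satisfies $M_L\simeq w$. The projective module
underlying $M$ is then isomorphic to $E$, so $M$ gives an $F$-point of $Y$.
\end{proof}

\section{Generic elements}\label{gen}

\subsection{Linear gerbes}
For an integral algebraic stack of finite type over a field, the
\emph{generic gerbe} is its residual gerbe at the generic point. For $[W/G]$
it is the gerbe $[O/G]$ over $K$.

\begin{defin}
A \emph{linear gerbe} is a gerbe $\cG$ over a finitely generated extension of
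$\ko$, with a bundle of algebras $\cA$ and an identification of the inertia
group with $\cA^\times$, acting on $\cA$ by conjugation. Isomorphisms of
linear gerbes must respect $\cA$. A \emph{bimodule} over $\cG$ is a vector
bundle $\cW$ with an $\cA$-bimodule structure such that the inertia acts by
conjugation. A \emph{torsor} under $\cW$ is the preimage $\cZ$ of $1$ in an
exact sequence of bimodules $0\to\cW\to\widetilde\cW\to\cA\to0$.
\end{defin}

In particular, $\cW$ is a torsor under itself. The stabilizer of a point $z$
of a torsor is the unit group of the algebra $\{a\mid az=za\}$. So the generic
gerbe $\cZ_\eta$ of $\cZ$ is again linear.

Dividing the inertia by $1+\rad\cA$, we get a linear gerbe $\overline\cG$ over
the same field, with the semisimple algebra $\cA/\rad\cA$. We call it the
\emph{reduced} gerbe. A \emph{simple successor} of a reduced gerbe $\cG$ is
the reduced generic gerbe either of a simple bimodule over $\cG$ or of
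$\cG\times\mathbb A^1$. A \emph{successor} is the result of finitely many
(possibly zero) such steps.

\begin{lemma}[Regularization]\label{reg}
If $\cZ$ is a torsor over a linear gerbe $\cG$, then $\overline{\cZ_\eta}$ is
a successor of $\overline\cG$.
\end{lemma}

\begin{proof}
If $\cW_0\subset\cW$ is a subbimodule, then over the generic gerbe of
$\cZ/\cW_0$ the stack $\cZ$ is a torsor under $\cW_0$. By induction on the
rank we may therefore assume that $\cW$ is simple. Then $R=\rad\cA$ kills
$\cW$ on both sides. Hence
\[
 \partial:R\to\cW,\qquad\partial(a)=az-za,
\]
does not depend on the point $z$ and is a homomorphism of bimodules. The
element $1+a$ acts on $\cZ$ as the translation by $\partial(a)$.

If $\partial\ne0$, it is surjective. Then $1+R$ is transitive on the fibres,
so $\cZ$ is a gerbe over the same field as $\cG$. Its algebra $\cA'$ satisfies
$\cA'+R=\cA$, whence $\overline\cZ\simeq\overline\cG$.

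If $\partial=0$, the affine bundle $\cZ$ comes from $\overline\cG$. Vector
bundles on $\overline\cG$ form a semisimple category, since the inertia is
reductive and the characteristic is $0$. So $\cZ$ has a section, i.e.\
$\cZ\simeq\cW$. The stabilizers in $\cW$ over $\cG$ and over $\overline\cG$
differ only by $1+R$. Thus $\overline{\cZ_\eta}$ is a simple successor of
$\overline\cG$.
\end{proof}

\subsection{Standard gerbes}
In the following table $V$ runs through vector spaces of dimension $h$ and
$a\in\End V$ is regular semisimple. We write $\langle a\rangle$ for the
unital algebra generated by $a$. The gerbe $\cS_\tau(h)$ is the generic gerbe
of the stack of the indicated objects.
\[
\begin{array}{lll}
 \text{gerbe}&\text{objects}&\text{algebra}\\[2pt]
 \cS_0(h),\ h\ge1\qquad&V&\End V\\
 \cS_1(h),\ h\ge2&(V,a)&\langle a\rangle\\
 \cS_2(h),\ h\ge2&(V,a,b),\ b\in\End V/\langle a\rangle\qquad&\text{scalars}
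\end{array}
\]
The field of $\cS_0(h)$ is $\ko$. The field of $\cS_1(h)$ is freely generated
by the coefficients of the characteristic polynomial of $a$. Denote by $K_h$
the field of $\cS_2(h)$; its transcendence degree is $h^2-h+1$. Since
$\End V=\langle a\rangle\oplus\langle a\rangle^\perp$ for the trace form, the
field of invariants of two $h\times h$ matrices is obtained from $K_h$ by
adjoining $h$ variables (cf.\ \cite{Pro}).

A \emph{standard gerbe} of \emph{size} $\sum h_j$ is the generic gerbe of a
product
\begin{equation}\label{stand}
 \mathbb A^s\times\textstyle\prod_j\cS_{\tau_j}(h_j).
\end{equation}
We denote by $\cV_j$ the tautological bundle of the $j$-th factor. Its scalar
automorphisms form a central subgroup of the inertia.

\begin{lemma}\label{rank}
Suppose that the scalars of $\cV_j$ act on a vector bundle over a standard
gerbe with weights $\varepsilon_j\in\{0,1,-1\}$. Then the rank of this bundle
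is divisible by $\prod_{\varepsilon_j\ne0}h_j$.
\end{lemma}

\begin{proof}
Let $H=\prod\GL_{h_j}$ act by conjugation on
$Y=\mathbb A^s\times\prod\Mat_{h_j}^2$. Pull the bundle back to the generic
gerbe of $[Y/H]$ and extend it to an equivariant coherent sheaf on $Y$ with
the same central weights. By homotopy invariance of equivariant $K$-theory
\cite{Th}, its class is an integral combination of the classes
$\mathcal O_Y\otimes\rho$, where $\rho=\bigotimes\rho_j$ is an irreducible
representation of $H$. The centre of $H$ acts trivially on $Y$, so only those
$\rho$ with central weights $\varepsilon_j$ are needed. The determinant of
$\rho_j$ is a power of $\det$, so $h_j$ divides $\varepsilon_j\dim\rho_j$.
\end{proof}

\begin{prop}\label{succ}
A successor of a standard gerbe of size $N$ is standard, of size at most $N$.
\end{prop}

\begin{proof}
We use induction on $N$. It is enough to consider the successor given by one
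simple bimodule $\cW$. Set $\cV=\bigoplus\cV_j$. Geometrically, every simple
bimodule is a summand of $\End\cV$. The bundle of bimodule homomorphisms
$\End\cV\to\cW$ is therefore nonzero. The inertia acts trivially on it, so it
has a nonzero section. Hence $\cW$ is a quotient of some $\Hom(\cV_i,\cV_j)$.

\emph{Loops.} Let $i=j$. If the inertia acts trivially on $\cW$, we only
increase $s$. This covers the cases $h_j=1$ and $\tau_j=2$. Suppose that
$h_j\ge2$. If $\tau_j=0$, then $\cW=\End\cV_j$, and $\tau_j$ becomes $1$. If
$\tau_j=1$, then $\End\cV_j=\langle a\rangle\oplus\langle a\rangle^\perp$, and
the inertia acts trivially on the first summand. Geometrically the second one
is the sum of pairwise non-isomorphic one-dimensional bimodules, indexed by
ordered pairs of distinct eigenvalues of $a$. The Galois group of the
characteristic polynomial is the full symmetric group, so this summand is
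simple. Adding it replaces $\tau_j=1$ by $\tau_j=2$.

\emph{Edges.} Let $i\ne j$. By Lemma~\ref{rank}, $\Hom(\cV_i,\cV_j)$ has no
proper nonzero subbundles, so it equals $\cW$. Thus we must consider the stack
of the data \eqref{stand} together with a map $c:V_i\to V_j$, which we may
suppose to be of maximal rank.

We build this stack in another order. The spaces $V_l$ together with $c$ form
the gerbe $BA^\times$, where $A$ is the $\ko$-algebra of tuples of
endomorphisms commuting with $c$. The algebra $A/\rad A$ is a product of
matrix algebras, so the reduced gerbe is standard, of size
$N-\min(h_i,h_j)<N$. Now add, one after another, the operators $a_l$, the
classes $b_l$ and the $s$ variables. Each $a_l$ runs through the bimodule
$\End\cV_l$. Once $a_l$ is chosen, the current algebra acts on $V_l$ through
$\langle a_l\rangle$, so $b_l$ also runs through a bimodule. By
Lemma~\ref{reg}, the resulting reduced generic gerbe is a successor of a
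standard gerbe of smaller size, and the induction hypothesis applies.
\end{proof}

\subsection{The generic orbit}

\begin{theorem}\label{generic}
Let $W$ be a finite dimensional bimodule over a finite dimensional
$\ko$-algebra $E$, and let $\delta_1,\dots,\delta_t$ be the vector dimensions
of the indecomposable summands of its generic element.
\begin{enumerate}
\item The reduced generic gerbe of $[W/G]$ is standard. It has one factor
$\cS_2(\gcd\delta_i)$ for each $i$ with $\gcd\delta_i>1$, and no other factors
of type $\cS_2$. Thus $K$ is purely transcendental over the free composite of
the corresponding fields $K_h$.
\item The generic orbit $O$ has a point over a finite extension $K'$ of $K$
that is purely transcendental over $\ko$.
\item $O(K)\ne\emptyset$ if and only if all $\delta_i$ are indivisible. In
this case $K$ is purely transcendental over $\ko$.
\end{enumerate}
\end{theorem}

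\begin{proof}
(1) The stack $[W/G]$ is a bimodule over $BG$, and $\overline{BG}$ is
standard. Let $\cG=[O/G]$. By Lemma~\ref{reg} and Proposition~\ref{succ},
$\overline\cG$ is standard; write it as in \eqref{stand}.

Let $e$ be a primitive idempotent endomorphism of a generic element, and let
$\delta$ be its vector dimension. Modulo the radical, $e$ belongs to one
factor, say the $j$-th. Its rank on $\cV_j$ is $1$ if $\tau_j\le1$, and is
$h_j$ if $\tau_j=2$. The line bundle $\det\cV_j$ on $\cG$ extends to an
equivariant line bundle on the affine space $W$. So it is given by a character
$\prod_i(\det S_i)^{c_i}$ of $G$. Evaluating at $1-e+\lambda e$, we see that
$\sum c_i\dim eS_i$ is the rank of $e$ on $\cV_j$. Hence $\gcd\delta=1$ if
$\tau_j\le1$, and $\gcd\delta$ divides $h_j$ if $\tau_j=2$.

In the latter case regard $S_i$ as a bundle on $\cG$. The graded bundle of its
radical filtration lives on $\overline\cG$. The part of it belonging to the
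$j$-th factor has rank $\dim eS_i$, which is divisible by $h_j$ by
Lemma~\ref{rank}. So $\gcd\delta=h_j$.

(2) Let $K'$ be obtained from $K$ by adjoining the eigenvalues of $a$ for each
factor $\cS_2(h)$. Over $K'$ such a factor has the following point: $a$ is
diagonal, $b$ has zero diagonal, and $b_{1l}=1$ for $l>1$. The eigenvalues and
the remaining entries of $b$ freely generate the extended field of this
factor. For a factor $\cS_1(h)$ take the companion matrix. Thus $K'$ is purely
transcendental over $\ko$ and $\overline\cG$ has a $K'$-point.

This point lifts to $\cG$. Indeed, the quotients of the filtration of
$1+\rad\cA$ by the powers of the radical are vector groups, and their Galois
cohomology vanishes in positive degrees. Finally, $G$-torsors over a field are
trivial, so a $K'$-point of $[O/G]$ comes from $O(K')$.

(3) If all $\delta_i$ are indivisible, then $K'=K$. Conversely, if
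$O(K)\ne\emptyset$, then $\overline\cG=BA^\times$ for a $K$-algebra $A$. A
factor $\cS_2(h)$ would give a direct factor $K$ of $A$. It would yield a line
bundle of weight $1$ for this factor and $0$ for the others, contrary to
Lemma~\ref{rank}.
\end{proof}

\section{Enveloping skew fields}\label{env}

Let $\gG=\gl(P,\La)$ and $G=\GL(P,\La)$. We apply the previous notation to the
bimodule $W=\gG^*$, so that $K=\ko(\gG^*)^G$.

\begin{theorem}\label{main}\
\begin{enumerate}
\item The centre of $D(\gG)$ is isomorphic to the field $K$ described in
Theorem~\ref{generic}\,(1). There is a finite extension $K'$ of $K$, purely
transcendental over $\ko$, such that $D(\gG)\otimes_KK'$ is a Weyl field over
$K'$.
\item The following conditions are equivalent:
 \begin{enumerate}
 \item $\gG$ satisfies the Gelfand--Kirillov conjecture;
 \item $D(\gG)$ is a Weyl field over its centre;
 \item the generic coadjoint orbit has a $K$-point;
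 \item every indecomposable summand of a generic element of $\gG^*$ has
 indivisible vector dimension.
 \end{enumerate}
\end{enumerate}
\end{theorem}

The isomorphism of the centre with the field of invariants is due to
Rentschler and Vergne \cite{RV}; we shall reprove it in the form we need. The
proof of the theorem requires a class of algebras that is stable under
reduction.

\begin{defin}
A \emph{triple} $T=(E,I,\varphi)$ over a field $F$ consists of a finite
dimensional $F$-algebra $E$, a nilpotent ideal $I$ and a functional
$\varphi\in I^*$ with $\varphi([E,I])=0$. We set
\[
 \gX(T)=\{f\in E^*\mid f|_I=\varphi\},\qquad
 U(T)=U(E)/(x-\varphi(x)\mid x\in I),
\]
where $U(E)$ is the enveloping algebra of the Lie algebra $E$.
\end{defin}

Suppose that $I\ne R=\rad E$. Let $s$ be maximal with $R^s\not\subseteq I$,
and put
\[
 J_1=R^s+I,\qquad J_0=\{x\in J_1\mid\varphi([x,J_1])=0\}.
\]
Note that $J_1^2\subseteq I$. For $x,y\in J_1$ and $a\in E$ we have
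\[
 \varphi([ax,y])=\varphi([x,ya]),\qquad\varphi([xa,y])=\varphi([x,ay]),
\]
so $J_0$ is an ideal. If $J_0\ne I$, we set $J=J_0$ (the \emph{abelian case}).
Otherwise we set $J=J_1$ (the \emph{symplectic case}); then $\varphi([x,y])$
is a symplectic form on $J/I$.

For an extension $\psi\in J^*$ of $\varphi$, let
$E'=\End(\psi)=\{a\in E\mid\psi([a,J])=0\}$. In the abelian case $J\subseteq
E'$, and we set $T'=(E',J,\psi)$. In the symplectic case $E=E'+J$ and
$E'\cap J=I$, and we set $T'=(E',I,\varphi)$. In both cases the codimension of
the ideal decreases.

\begin{lemma}\label{classical}
Restriction to $E'$ maps the set of extensions of $\psi$ to $E$ onto
$\gX(T')$. Two such extensions are conjugate under $E^\times$ if and only if
their restrictions are conjugate under $E'^\times$. In the symplectic case all
extensions $\psi$ of $\varphi$ to $J$ are conjugate.
\end{lemma}

\begin{proof}
For $y\in J$ and $x\in E$ we have
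\begin{equation}\label{conj}
 (1+y)^{-1}x(1+y)-x=[x,y]+[y'x,y],\quad\text{where }y'=(1+y)^{-1}-1.
\end{equation}
In the abelian case $\psi([y'x,y])=0$, so $1+y$ translates the extensions of
$\psi$ by the functional $x\mapsto\psi([x,y])$. By the definition of $E'$,
these functionals fill $(E/E')^*$. Hence $1+J$ is transitive on the fibres of
the restriction map. In the symplectic case this map is bijective. Since
$E'^\times$ is the stabilizer of $\psi$, the first two claims follow. If
$x\in J$, then $y'x\in I$, so $1+y$ translates $\psi$ by
$x\mapsto\varphi([x,y])$. This gives the last claim.
\end{proof}

Starting from $f\in\gX(T)$, take $\psi=f|_J$, pass to $f|_{E'}\in\gX(T')$ and
repeat. We obtain the \emph{reduction sequence} of $f$. It consists of triples
$T_i=(E_i,I_i,\varphi_i)$ and functionals $f_i\in\gX(T_i)$, $0\le i\le r$,
together with the restrictions $\psi_0,\dots,\psi_{r-1}$. It stops when
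$I_r=\rad E_r$.

Let $S$ be a semisimple subalgebra complementary to $I_r$ in $E_r$. Then
$\gX(T_r)=S^*$ and $U(T_r)=U(S)$. The choice of $S$ is immaterial: any two
are conjugate under $1+I_r$, which acts trivially on $\gX(T_r)$ and on
$U(T_r)$ by \eqref{conj}. We identify $S^*$ with $S$ by the reduced trace. An
element of $\gG^*_\Om$ is reduced starting from the triple $(\gG_\Om,0,0)$.

\begin{lemma}\label{split}
Let $f\in\gG^*_\Om$ be generic, and suppose that all $\psi_i$ are defined over
a subfield $F\subseteq\Om$. Then the $F$-algebra $S$ is a product of matrix
algebras over $F$ and a commutative algebra. The coefficients of the
characteristic polynomials of the matrix components of $f_r$ are
algebraically independent over $\ko$. In particular, $f_r$ is semisimple.
\end{lemma}

\begin{proof}
Suppose first that the coordinates of $f$ are algebraically independent over
$\ko$. Let $F_i=\ko(\psi_0,\dots,\psi_{i-1})$. The restriction maps of
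Lemma~\ref{classical} are affine and surjective. So, by induction,
\begin{equation}\label{indep}
 f_i\text{ is a generic point of the affine space }\gX(T_i)\text{ over }F_i.
\end{equation}
This proves the claim about $f_r$, which is invariant under conjugation.

The choice of $J$ commutes with isomorphisms and field extensions, so it can
be made over a linear gerbe. Let $\cG_0=BG$. Let $\cG_{i+1}$ be the generic
gerbe of the torsor over $\cG_i$ formed by the extensions of $\varphi_i$ to
$J$. The algebra of $\cG_i$ is $E_i$. By Lemma~\ref{reg} and
Proposition~\ref{succ}, $\overline{\cG_r}$ is standard. By \eqref{indep}, the
sequence $(\psi_i)$ of any generic $f$ is a point of $\cG_r$, in our case an
$F$-point. So $S$ is the algebra of an $F$-point of a standard gerbe, and it
has the stated form.
\end{proof}

The same reduction can be made for enveloping algebras.

\begin{lemma}\label{quantum}
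Let $T$ and $\psi$ be defined over $F$. There is an injective map
$\gp'\mapsto\gp$ from the ideals of $U(T')$ to the ideals of $U(T)$. It is
compatible with isomorphisms of pairs $(T,\psi)$ and with homomorphisms of
fields, and it has the following properties.
\begin{enumerate}
\item If $B=U(T')/\gp'$ is a domain, so is $U(T)/\gp$, and for some $n$
\[
 \Frac(U(T)/\gp)\simeq\Frac(A_n(F)\otimes B).
\]
\item In the abelian case, if $B\ne0$, the image of $U(J)$ in $U(T)/\gp$ is
the coordinate ring of the closure of the orbit of $\psi$ in $J^*$.
\item Suppose that $T$ is defined over a subfield $F_0$ and that $\psi$ is a
generic point over $F_0$ of the space of extensions of $\varphi$. If $\gp'$
meets $U(T')_{F_0(\psi)}$ in zero, then $\gp$ meets $U(T)_{F_0}$ in zero.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The symplectic case.} The elements $y-\psi(y)$, $y\in J$, form a
symplectic space $M\simeq J/I$ in $U(T)$ and generate a Weyl algebra $A$. For
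$a\in E'$ the operator $\operatorname{ad}a$ preserves $M$ and lies in
$\mathfrak{sp}(M)$. It is therefore induced by a unique element $q(a)$ in the
span of the squares of elements of $M$. The map $q$ is a Lie homomorphism
vanishing on $I$. Hence $a\mapsto a-q(a)$ defines a homomorphism from $U(T')$
to the centralizer of $A$.

The resulting map $A\otimes U(T')\to U(T)$ is bijective. Indeed, give $A$
degree $0$ and $E'$ degree $1$. By the Poincar\'e--Birkhoff--Witt theorem,
both graded spaces are then $A\otimes\operatorname{Sym}(E'/I)$. We set
$\gp=A\otimes\gp'$, and all claims follow.

\emph{The abelian case.} Let $\gp$ be the annihilator of the coinduced module
$N=\Hom_{U(E')}(U(E),B)$. Take $X$ as in Lemma~\ref{section}. It is open both
in an affine space of dimension $n=\dim E/E'$ and in the orbit
$E^\times/E'^\times$ of $\psi$. Restricting right invariant vector fields to
$X\times E'^\times$, we get a homomorphism
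\[
 U(E)\to\cD(X)\otimes U(E'),
\]
where $\cD(X)$ is the ring of differential operators on $X$. These fields
trivialize the tangent bundle, so the image spans the target as a left
$F[X]$-module. An element $\xi\in J$ goes to the $J$-valued function
$x\mapsto x^{-1}\xi x$. We thus obtain
\[
 \pi:U(T)\to\cD(X)\otimes U(T'),
\]
and for $\xi\in J$ the element $\pi(\xi)$ is the restriction of the linear
function $\xi$ to the orbit of $\psi$.

By the Poincar\'e--Birkhoff--Witt theorem, $N$ is the module of formal
$B$-valued functions on $X$ at the point $1$. This is a faithful
$\cD(X)\otimes B$-module. Hence
\[
 \gp=\pi^{-1}(\cD(X)\otimes\gp').
\]
This proves (2) and the compatibility with field extensions.

Let $\cD=F(X)\otimes_{F[X]}\cD(X)$, which is an Ore localization of $A_n(F)$.
The field $F(X)$ is the field of fractions of $\pi(U(J))$. So every element of
$\cD\otimes U(T')$ has the form $\pi(v)^{-1}\pi(u)$ with $v\in U(J)$ and
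$u\in U(T)$. This gives (1). It also shows that
$\cD\otimes\gp'=F(X)\,\pi(\gp)$, whence the injectivity.

Finally, let $u\in\gp\cap U(T)_{F_0}$ in the situation of (3). We may choose
$X$ over $F_0(\psi)$, and then the hypothesis gives $\pi(u)=0$. So $u$ kills
the module coinduced from $U(T')$. As $U(E)$ is free over $U(E')$, it follows
that $u$ lies in the right ideal generated by the elements $\xi-\psi(\xi)$,
$\xi\in J$. Write $u=\sum v_\alpha\eta^\alpha$, where $\eta^\alpha$ are the
ordered monomials in a basis of $E$ modulo $J$ defined over $F_0$. The
coefficients $v_\alpha$ are polynomial functions over $F_0$ on the space of
extensions of $\varphi$ to $J$. We get $v_\alpha(\psi)=0$. Since $\psi$ is a
generic point, $u=0$.
\end{proof}

We can now attach an ideal $\gp(f)\subset U(T)$ to each $f\in\gX(T)$. The
Harish-Chandra isomorphism identifies the centre of $U(S)$ with the invariant
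polynomials on $S^*$, so $f_r$ defines a central character of
$U(T_r)=U(S)$. Let $\gp(f_r)$ be the ideal generated by its kernel. The
quotient by this ideal is a domain \cite[Chapter~8]{Di}. Applying
Lemma~\ref{quantum} $r$ times, we get ideals $\gp(f_i)\subset U(T_i)$ and,
finally, $\gp(f)$. The construction commutes with isomorphisms of triples and
with homomorphisms of fields.

\begin{prop}\label{ideals}
Let $f,\tilde f\in\gG^*_\Om$ be generic.
\begin{enumerate}
\item $\gp(f)=\gp(\tilde f)$ if and only if $f$ and $\tilde f$ are conjugate.
\item $\gp(f)\cap U(\gG)=0$.
\item If $f$ is defined over $F\subseteq\Om$, then $\Frac(U(\gG_F)/\gp(f))$ is
a Weyl field over $F$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Ideals are stable under the connected group $G_\Om$, so conjugate elements
give the same ideal. We prove the converse for all triples over $\Om$ and all
functionals whose reduction sequences end with semisimple elements, by
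induction on $\dim E/I$. If $I=\rad E$, it says that invariant polynomials
separate semisimple orbits.

Otherwise $f|_J$ and $\tilde f|_J$ are conjugate. This follows from
Lemma~\ref{classical} in the symplectic case and from
Lemma~\ref{quantum}\,(2) in the abelian case. So we may suppose that they are
equal. The injectivity in Lemma~\ref{quantum} gives
$\gp(f_1)=\gp(\tilde f_1)$. By induction $f_1$ and $\tilde f_1$ are conjugate,
and by Lemma~\ref{classical} so are $f$ and $\tilde f$.

(2) By (1) we may suppose that \eqref{indep} holds. The central character of
$f_r$ is then injective on the centre of the domain $U(T_r)_{F_r}$. Hence
$\gp(f_r)$ meets this domain in zero. Now apply Lemma~\ref{quantum}\,(3)
repeatedly.

(3) By Lemma~\ref{split}, the Lie algebra $S$ is the sum of an abelian algebra
and $\mathfrak s_F$, where $\mathfrak s$ is a sum of algebras $\gl_h(\ko)$.
Moreover, the central character embeds the centre $C$ of $U(\mathfrak s)$ in
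$F$. So $U(T_r)/\gp(f_r)=U(\mathfrak s)\otimes_CF$. By \cite{GK},
$D(\mathfrak s)$ is a Weyl field over $\Frac C$. Hence
$\Frac(U(T_r)/\gp(f_r))$ is a Weyl field over $F$, and it remains to apply
Lemma~\ref{quantum}\,(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(1) Let $f\in O(\Om)$ be the tautological element, $\gp=\gp(f)$ and
$D=D(\gG)$. By Proposition~\ref{ideals}, $D$ embeds in
$\widetilde D=\Frac(U(\gG_\Om)/\gp)$, which is a Weyl field over $\Om$. The
centre $Z$ of $D$ commutes with $\gG$ and with $\Om$. So it lies in the centre
$\Om$ of $\widetilde D$. The ring $D\otimes_Z\Om$ is simple, hence embeds in
$\widetilde D$. Therefore $\gp=\gp_Z\otimes_Z\Om$, where $\gp_Z$ is the kernel
of $U(\gG_Z)\to D$, and
\begin{equation}\label{DZ}
 D=\Frac(U(\gG_Z)/\gp_Z).
\end{equation}

Let $\sigma\in\Aut(\Om/\ko)$. If $\sigma$ is the identity on $Z$, then
$\sigma\gp=\gp$. Conversely, if $\sigma\gp=\gp$, then $\sigma$ acts on
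$\widetilde D$ and fixes $\gG$, so it fixes $D$ and $Z$ pointwise. On the other
hand, $\sigma\gp=\gp(\sigma f)$. By Proposition~\ref{ideals}\,(1), it equals
$\gp$ if and only if $\sigma f$ is conjugate to $f$, i.e.\ if and only if
$\sigma$ is the identity on $K$. Thus $\Aut(\Om/Z)=\Aut(\Om/K)$. Since $\Om$ is
algebraically closed of characteristic $0$, we get $Z=K$.

Take $K'\subseteq\Om$ and $f'\in O(K')$ as in Theorem~\ref{generic}\,(2). Then
$\gp(f')=\gp_K\otimes_KK'$. The ring $D\otimes_KK'$ is a domain of finite
dimension over $D$, hence a skew field. By \eqref{DZ} it equals
$\Frac(U(\gG_{K'})/\gp(f'))$, which is a Weyl field over $K'$ by
Proposition~\ref{ideals}\,(3).

\smallskip
(2) The equivalence of (c) and (d) is Theorem~\ref{generic}\,(3). If they
hold, we can take $K'=K$ above, which gives (a). Clearly (a) implies (b).

Suppose (b). Then $D$ is a non-splitting $K$-algebra. We show by induction on
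$i$ that $f\in O(\Om)$ can be chosen so that:
\begin{itemize}
\item $\psi_0,\dots,\psi_{i-1}$, and hence $T_i$, are defined over $K$;
\item $\gp(f_i)$ is defined over $K$, and the $K$-algebra
$B_i=U(T_i)_K/\gp(f_i)$ embeds in $D$.
\end{itemize}
For $i=0$ this is \eqref{DZ}.

Observe that the first condition already implies that the $E_i^\times$-orbit
of $f_i$ and the ideal $\gp(f_i)$ are defined over $K$. Indeed, for
$\sigma\in\Aut(\Om/K)$ the element $\sigma f$ is conjugate to $f$ and has the
same $\psi_0,\dots,\psi_{i-1}$. So $\sigma f_i$ is conjugate to $f_i$ by
Lemma~\ref{classical}.

Let $i<r$. The orbit $Y$ of $\psi_i$ is then defined over $K$ too. In the
symplectic case $Y$ is an affine space, so it has a $K$-point. In the abelian
case $K(Y)$ embeds in $\Frac B_i\subseteq D$ by Lemma~\ref{quantum}\,(2). It is
therefore non-splitting, and $Y$ has a $K$-point by Lemma~\ref{descent}. The
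group $E_i^\times$ fixes the preceding $\psi_j$. Conjugating $f$ by an element
of it, we make $\psi_i$ rational over $K$. By the observation above,
$\gp(f_{i+1})$ is defined over $K$. By Lemma~\ref{quantum}\,(1), applied over
$K$, the algebra $B_{i+1}$ embeds in $\Frac B_i\subseteq D$. This completes the
induction.

For $i=r$, Lemma~\ref{split} shows that $S$ is a product of matrix algebras
over $K$ and a commutative algebra. The orbit of $f_r$ is regular semisimple
and defined over $K$, so companion matrices give a $K$-point of it. Extending
this point back through the reduction sequence by Lemma~\ref{classical}, we
obtain a $K$-point of $O$. Thus (b) implies (c).
\end{proof}

\section{Bricks, centralizers and quivers}\label{appl}

Recall that an algebra is \emph{Dynkinian} if its derived category is that of
a Dynkin quiver. A \emph{seaweed} subalgebra of $\gl_n$ is an intersection of
two parabolic subalgebras whose sum is $\gl_n$; in particular, every parabolic
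subalgebra is one. Seaweed subalgebras are closed under matrix multiplication.

\begin{coro}
Suppose that a generic element of $\gl^*(P,\La)$ is a direct sum of bricks; for
instance, this is so if its stabilizer is reductive. Then $\gl(P,\La)$
satisfies the Gelfand--Kirillov conjecture. In particular, the conjecture holds
\begin{enumerate}
\item whenever $\gl^*(P,\La)$ contains a brick;
\item for all $P$, if $\La$ is Dynkinian;
\item for all seaweed subalgebras of $\gl_n$.
\end{enumerate}
\end{coro}

\begin{proof}
We must show that the vector dimension $\delta$ of a brick is indivisible.
Bricks form an open set, so the generic element of vector dimension $\delta$ is
a brick. The codimension of a coadjoint orbit equals the dimension of its
stabilizer. Hence the field of invariants in vector dimension $\delta$ has
transcendence degree $1$. If $h=\gcd\delta>1$, this field contains $K_h$ by
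Theorem~\ref{generic}\,(1). This is impossible, since $h^2-h+1\ge3$.

The hypothesis holds in case (1) by openness, in case (2) by \cite{Dr} (see
\cite[Section~5]{BD}), and in case (3) by Panyushev's theorem that the generic
stabilizer of such an algebra is a torus \cite{Pa}.
\end{proof}

In the next case the generic summands are usually not bricks.

\begin{coro}
The centralizer of any matrix in $\gl_n$ satisfies the Gelfand--Kirillov
conjecture.
\end{coro}

\begin{proof}
Condition (d) can be checked on direct factors, so we may suppose that the
matrix is nilpotent. Then its centralizer is $E=\End_{\ko[t]}(\bigoplus V_i)$,
where $V_i=\ko[t]/(t^{\lambda_i})$. Let $W_0\subseteq E^*$ consist of the
functionals vanishing on $\Hom(V_i,V_j)$ for all $i\ne j$. Every element of
$W_0$ is a direct sum of elements whose vector dimensions are unit vectors. So
it suffices to show that $G\cdot W_0$ is dense in $E^*$.

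Choose distinct nonzero scalars $c_i$. Let $f\in W_0$ be given on $\End V_i$ by
$c_i$ times the coefficient of $t^{\lambda_i-1}$. Suppose that $i\ne j$ and
$\lambda_i\le\lambda_j$. The spaces $\Hom(V_i,V_j)$ and $\Hom(V_j,V_i)$ have the
bases
\[
 x_p:1\mapsto t^{\lambda_j-\lambda_i+p},\qquad y_q:1\mapsto t^q
 \qquad(0\le p,q<\lambda_i).
\]
The value $f([x_p,y_q])$ is zero for $p+q>\lambda_i-1$. For $p+q=\lambda_i-1$ it
equals $c_j$ or $c_j-c_i$. So this pairing is nondegenerate. Hence the tangent
space to the orbit of $f$ and the space $W_0$ together span $E^*$, and the map
$G\times W_0\to E^*$ is dominant.
\end{proof}

Finally, let $Q$ be a quiver and $d$ be a vector dimension. Let $R(Q,d)$ be the
space of its representations and $\gl(d)=\bigoplus\gl_{d_i}$. Recall that $d$
is a \emph{Schur root} if a generic representation in $R(Q,d)$ is a brick.

\begin{coro}\label{quiver}
Let $d$ be a Schur root of $Q$. The Lie algebra $\gl(d)\ltimes R(Q,d)^*$, with
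abelian ideal $R(Q,d)^*$, satisfies the Gelfand--Kirillov conjecture if and
only if $d$ is indivisible.
\end{coro}

\begin{proof}
This is the Lie algebra of the trivial extension $E$ of the algebra
$\prod\Mat_{d_i}$ by the bimodule $R=R(Q,d)^*$. For generic $f\in E^*$ the
restriction $f|_R$ is a generic representation of $Q$. An idempotent of
$\End(f)$ gives, modulo $R$, an idempotent endomorphism of this representation,
so it equals $0$ or $1$. Thus $f$ is indecomposable, of vector dimension $d$,
and Theorem~\ref{main} applies.
\end{proof}

Example~\ref{ex} corresponds to the quiver with two loops at the vertex $1$ and
one arrow $2\to1$. The vector $(m,n)$ with $n\le m$ is a Schur root of it,
since only scalars commute with two generic matrices and a generic map
$\ko^n\to\ko^m$ is injective.

\end{document}
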